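\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Approximating TSP in Low-Density Networks\\ and Graphs of Weighted Polynomial Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend polynomial expansion to edge-weighted graphs, and give a deterministic efficient PTAS for the traveling salesman problem (TSP) on every class that has it. The main application is to low-density networks in $\R^d$ in which an edge costs its length, or any concave function of its length. Such networks can have arbitrarily many scales and can contain subdivided expanders, which defeats both the geometric and the minor-based techniques. The algorithm also handles intersection graphs of fat objects of arbitrary size and depth under Euclidean weights. Weighted minor-free graphs, doubling metrics, and unweighted graphs of polynomial expansion are special cases.

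We also prove matching hardness. If an edge of length $t$ costs $t^\gamma$, then TSP on low-density networks has a PTAS if and only if $0\le\gamma\le1$, assuming $\mathrm{P}\ne\mathrm{NP}$.
\end{abstract}

\section{Introduction}

\paragraph{Motivation.}
The classical approximation schemes for TSP exploit one of two things. Either the metric has low dimension, so that a tour can enter each region through a few portals, or the graph excludes a minor, so that contracting a light set of edges leaves bounded treewidth. A road map need not have either property. Roads cross, and two points that are close on the map may be far apart in the network. A more realistic assumption is \emph{low density}: no disk meets many edges that are longer than its diameter.

Har-Peled and Quanrud \cite{HQ17} showed that low density, and more generally polynomial expansion, yields approximation schemes for many unweighted packing and covering problems. They asked whether the same holds for TSP. Here the weights are part of the problem, and with arbitrary weights the answer is negative. Our goal is to find out which weights are harmless. Above all, we want to handle the case where an edge costs its length.

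\paragraph{Plan of attack.}
Two difficulties meet in a low-density network. Its edges may have arbitrarily many scales, and at any scale it may contain an expander whose edges are drawn as long paths. No light contraction reduces such a graph to bounded treewidth. However, a tour has to visit all the vertices of a long path anyway. The only expensive decision is whether to traverse the path an odd number of times, and parity problems can be solved exactly. We therefore simplify the graph one scale at a time. Small parts are solved by brute force, expander-like parts are solved as $T$-join problems, and the error is charged to the weight that disappears.

\begin{figure}[t]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Input & Edge weight & Earlier work & This paper\\
\hline
Low-density networks & concave in the length & no PTAS known & EPTAS: Theorem \ref{t:networks}\\
Low-density networks & length$^\gamma$, $\gamma\notin[0,1]$ & & APX-hard: Theorem \ref{t:hard}\\
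Fat objects, any depth & distance of centers & no PTAS known & EPTAS: Theorem \ref{t:fat}\\
\hline
Polynomial expansion & bounded ratio & asked in \cite{HQ17} & case of Theorem \ref{t:main}\\
Excluded minor & arbitrary & EPTAS \cite{DHK11,BLW17} & case of Theorem \ref{t:main}\\
Doubling metrics & distance & EPTAS \cite{BGK16,Got15} & case of Theorem \ref{t:fat}\\
\hline
\end{tabular}
\caption{Approximability of TSP. The dimension is fixed throughout.}
\label{f:summary}
\end{figure}

\subsection{Background}

\subsubsection{The optimization problem}
The input is a connected graph $G$ with positive rational edge weights $w$. A \emph{tour} is a closed walk that visits every vertex, and $\opt(G)$ is the least weight of a tour. A PTAS finds a tour of weight at most $(1+\eps)\opt(G)$ in polynomial time, for every fixed $\eps>0$. It is \emph{efficient} (an EPTAS) if the degree of the polynomial does not depend on $\eps$. Unless $\mathrm P=\mathrm{NP}$, there is no PTAS even for unweighted cubic graphs \cite{KS15}.

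\subsubsection{Graph classes}
\paragraph{Density.}
A set of objects in $\R^d$ has \emph{density} $\rho$ if every subset of $\R^d$ meets at most $\rho$ objects whose diameter is at least its own \cite{SOBV98,HQ17}. This gives two kinds of graphs: straight-line drawings whose edges are the objects, and intersection graphs whose vertices are the objects. We treat them together.

\paragraph{Polynomial expansion.}
An \emph{$r$-shallow minor} is obtained from a subgraph by contracting disjoint connected sets of radius at most $r$. A class has \emph{polynomial expansion} if the edge density of its $r$-shallow minors is bounded by a polynomial in $r$ \cite{NO12}. For subgraph-closed classes this is equivalent to having strongly sublinear separators \cite{DN16}.

\subsubsection{Further related work}
For planar graphs, approximation schemes for TSP were given by Grigni, Koutsoupias and Papadimitriou \cite{GKP95}, Arora et al.\ \cite{AGKKW98}, and Klein \cite{Kle08}. For minor-free graphs, Grigni \cite{Gri00} used separators to get a quasi-polynomial scheme in the unweighted case. Demaine, Hajiaghayi and Kawarabayashi \cite{DHK11} obtained a PTAS from the Robertson--Seymour structure theorem, and the light spanners of Borradaile, Le and Wulff-Nilsen \cite{BLW17} made it efficient. The Euclidean schemes \cite{Aro98,Mit99,RS98} were extended to doubling metrics \cite{BGK16,Got15}, and then to low highway dimension \cite{FF26}. Kisfaludi-Bak and Marx \cite{KM26} recently gave schemes for subset TSP and Steiner tree on certain geometric intersection graphs.

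\subsection{Our results}
We measure the depth of a minor relative to the weight of an edge that each of its clusters must contain. This leads to the notion of \emph{weighted polynomial expansion} (Definition \ref{d:exp}), and to the following results.
\begin{enumerate}[label=(\Alph*),itemsep=2pt]
\item \textbf{EPTAS for weighted polynomial expansion.} The algorithm is deterministic, and it needs no embedding or decomposition of the input. See Theorem \ref{t:main}.
\item \textbf{Low-density networks.} The scheme applies to both kinds of low-density graphs when the cost of an edge is a concave function of its length, for example the length itself. See Theorem \ref{t:networks}.
\item \textbf{Fat objects of arbitrary depth.} With Euclidean weights, the scheme applies to all intersection graphs of fat objects in $\R^d$, such as balls of arbitrary radii. See Theorem \ref{t:fat}.
\item \textbf{Hardness of approximation.} For costs of the form length$^\gamma$, the range $0\le\gamma\le1$ covered by (B) is exactly the range in which a PTAS exists, unless $\mathrm P=\mathrm{NP}$. See Theorem \ref{t:hard}.
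\end{enumerate}
Together, (A), (B) and (D) answer the question of Har-Peled and Quanrud, and show how the answer depends on the weights. Figure \ref{f:summary} gives the context. On classes where an EPTAS was already known we do not improve the running time, as our dependence on $1/\eps$ is triply exponential.

\paragraph{Technical contributions.}
The first new tool is a decomposition that holds in every graph. Given few terminals, one can contract a light set of edges so that every remaining part attaches at no more than two places (Lemma \ref{l:ports}). The second is a way to pick a \emph{dominant scale}, at which the much shorter edges are negligible in weight and the longer ones are negligible in number. This reduces the problem to one scale at a time (Lemma \ref{l:round}). It also gives a short proof that the greedy spanner is light (Lemma \ref{l:light}). Starting from a light spanner is the approach of \cite{AGKKW98,RS98}. Replacing a part that has a small boundary by an equivalent gadget is familiar from kernelization \cite{BFLPST16}.

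\medskip\noindent\textbf{Paper organization.}
Section \ref{s:prelim} defines weighted expansion and derives separators and light spanners from it. Section \ref{s:alg} contains the algorithm and its applications, and Section \ref{s:hard} contains the hardness result. We conclude in Section \ref{s:concl}.

\section{Preliminaries}\label{s:prelim}

\subsection{Weighted expansion}

\begin{defn}\label{d:exp}
Let $\Delta>0$ and $r\ge1$. A \emph{$(\Delta,r)$-cluster} is a subtree of $G$ that contains an edge of weight at least $\Delta$, and in which every path has weight at most $r\Delta$. A \emph{$(\Delta,r)$-minor} is a simple graph whose vertices are disjoint $(\Delta,r)$-clusters. Each of its edges is represented by an edge of $G$, of weight at most $r\Delta$, between the two clusters.

The graph $G$ has \emph{weighted expansion} $f$ if, for all $\Delta$ and $r$, every $(\Delta,r)$-minor with $N$ vertices has at most $f(r)N$ edges. The expansion is \emph{polynomial} if $f(r)=\kappa r^k$ for constants $\kappa,k\ge1$.
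\end{defn}

\begin{observation}\label{o:basic}
\begin{enumerate}[label=(\Alph*),itemsep=0pt]
\item Weighted expansion is preserved by taking subgraphs and by scaling the weights. Adding $a$ vertices, with any incident edges, increases $f$ by at most $a$.
\item Changing each weight by a factor of at most $c$ replaces $f(r)$ by $f(c^2r)$. Indeed, a $(\Delta,r)$-minor for the new weights is a $(\Delta/c,c^2r)$-minor for the old ones. In particular, irrational weights may be rounded.
\item A $K_h$-minor-free graph has weighted expansion $O(h\sqrt{\log h})$ under all weights \cite{Kos84}.
\item With unit weights, clusters exist only for $\Delta\le1$, so every $(\Delta,r)$-minor is an $r$-shallow minor. Thus polynomial expansion implies weighted polynomial expansion.
\end{enumerate}
\end{observation}

\subsection{Low-density networks}

\begin{defn}
A \emph{network} in $\R^d$ is a graph whose vertices are placed at points, and in which every edge $e$ has a \emph{length} $|e|>0$ that is at least the distance between its ends. It is \emph{$\rho$-dense} if for every $t>0$ and every ball of radius $t$, the edges of length at least $t$ that have an end in the ball have a vertex cover of size at most $\rho$.
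\end{defn}

This is close to the lanky graphs of Le and Than \cite{LT22}, except that we count the vertices of a cover rather than the edges.

\begin{example}\label{e:networks}
Both of the following are $2^{O(d)}\rho$-dense networks.

(A) A straight-line drawing, with crossings allowed, whose segments have density $\rho$. Indeed, a ball of radius $t$ can be covered by $2^{O(d)}$ balls of diameter $t$.

(B) The intersection graph of objects of density $\rho$ and positive diameter. Place each vertex at any point of its object. The length of an edge may be any positive number between the distance of its ends and the sum of the two diameters. Suppose an edge of length at least $t$ has an end in a ball of radius $t$. If the object at that end has diameter less than $t/2$, then the other object has diameter at least $t/2$. In either case, one of the two objects has diameter at least $t/2$ and meets the concentric ball of radius $3t/2$. There are at most $2^{O(d)}\rho$ such objects.
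\end{example}

A function $\varphi:(0,\infty)\to(0,\infty)$ is a \emph{cost function} if $\varphi(t)$ is nondecreasing and $\varphi(t)/t$ is nonincreasing. Every positive concave function is a cost function. For $\varphi\equiv1$, the next lemma corresponds to the result of \cite{HQ17} that low density implies polynomial expansion.

\begin{lemma}\label{l:network}
A $\rho$-dense network in $\R^d$ with weights $w(e)=\varphi(|e|)$, where $\varphi$ is a cost function, has weighted expansion $\rho\cdot O(r)^d$.
\end{lemma}

\begin{proof}
By covering a ball with smaller balls, there is an integer $D=\rho\cdot O(r)^d$ with the following property. For every $t$ and every ball of radius $3rt$, the edges of length at least $t$ with an end in the ball have a vertex cover of size at most $D$. Subgraphs of $(\Delta,r)$-minors are again such minors. So it suffices to find a cluster of degree at most $2D$ in any nonempty $(\Delta,r)$-minor.

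Call the edges of $G$ that represent edges of the minor \emph{links}. For a cluster $C$, let $t_C$ be the least number such that no edge of $C$, and at most $D$ links at $C$, are longer than $t_C$. Choose $C$ with $t=t_C$ minimum. Since $C$ has an edge of weight at least $\Delta$, we have $\varphi(t)\ge\Delta$. Thus an edge with $|e|\le t$ has weight at least $|e|\Delta/t$. A path of such edges inside a cluster therefore has length at most $rt$.

Let $U$ be the vertex cover above for the ball of radius $3rt$ around a vertex of $C$. Let $C'$ be joined to $C$ by a link of length at most $t$. We claim that $C'$ meets $U$. If $C'$ contains an edge of length at least $t$, walk towards it from the link. The first such edge on the way has an end in the ball and both ends in $C'$, so the claim holds. Otherwise all of $C'$ lies in the ball, and $t_{C'}\ge t$ implies that more than $D$ links at $C'$ have length at least $t$. Their other ends are distinct, so one of these links is covered by its end in $C'$.

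Hence at most $D$ links at $C$ have length at most $t$, and at most $D$ are longer.
\end{proof}

\subsection{Separators}

Weighted expansion says nothing about regions that have only light edges. We therefore need separators that leave such regions alone. The proof adapts the argument of Plotkin, Rao and Smith \cite{PRS94}. Constants may depend on $k$.

\begin{lemma}\label{l:sep}
Let $\Gamma$ be a multigraph in which some non-loop edges are called \emph{rigid}, and let $a,k\ge1$. Suppose that for every integer $h\ge1$, there are at most $ah^k$ trees in any family of disjoint, pairwise adjacent subtrees of $\Gamma$ that each contain a rigid edge and have no path with more than $2h+1$ edges. Then, for $\delta\in(0,1)$, one can compute in polynomial time a set $Z$ of at most $\delta|V(\Gamma)|$ vertices such that every component of $\Gamma-Z$ either has no rigid edge or has $O((a^2/\delta)^{4k+4})$ vertices.
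\end{lemma}

\begin{proof}
We first split a connected subgraph with $n\ge2$ vertices. Put $\sigma=1/(4k+4)$, $b=\lceil n^\sigma\rceil$ and $h=\lfloor 2b\log_2n\rfloor+1$. Maintain a vertex set $Z_0$ and a family $\mathcal K$ of trees as in the hypothesis, both initially empty. Let $W$ be the component with more than $n/2$ vertices that remains when $Z_0$ and the trees are removed. Stop if $W$ does not exist or has no rigid edge.

Otherwise, drop from $\mathcal K$ the trees that have no neighbor in $W$. This does not change $W$. Run a breadth-first search in $W$ from the two ends of a rigid edge, with layers $L_0,L_1,\dots$. If $L_{h+1}$ is empty, add a new tree to $\mathcal K$. It consists of the rigid edge and the search paths to one neighbor of each old tree, so it has at most $2+ah^{k+1}$ vertices.

If $L_{h+1}$ is not empty, then some $1\le i\le h$ satisfies
\[ |L_i|\le \min(|L_{<i}|,|L_{>i}|)/b. \]
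Indeed, otherwise each such $i$ has $|L_{\le i}|>(1+1/b)|L_{<i}|$ or $|L_{\ge i}|>(1+1/b)|L_{>i}|$, and each of these can happen at most $b\log_2n$ times. Add $L_i$ to $Z_0$ and charge it to the smaller side.

In both cases $W$ shrinks. A charged side has at most $n/2$ vertices, so it is disjoint from all later sets $W$. Thus $|Z_0|\le n/b$. When we stop, $Z_0$ and the trees together have $n/b+O(a^2h^{2k+1})=O(a^2n^{1-\sigma})$ vertices. After their removal, every component has at most $n/2$ vertices or no rigid edge.

Now repeatedly split every component that has a rigid edge and more than $s$ vertices. Splitting a component of size $n$ costs $O(a^2n^{-\sigma})$ per vertex, and the sizes at least halve. The total cost per vertex is $O(a^2s^{-\sigma})$, which is at most $\delta$ for $s$ as stated.
\end{proof}

\subsection{Light spanners}

The \emph{greedy spanner} \cite{ADDJS93} scans the edges by nondecreasing weight. It keeps an edge $uv$ if the edges kept so far contain no $u$--$v$ path of weight at most $(1+\eps)w(uv)$. It preserves all distances up to a factor of $1+\eps$. It also has the following property, which one sees by considering the last edge added on a cycle:
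\begin{equation}\label{eq:greedy}
\text{for every edge $e$, any other path between its ends is heavier than $(1+\eps)w(e)$.}
\end{equation}
As in \cite{BLW17}, we count the edges of one scale by contracting small trees. The accounting across scales is different.

\begin{lemma}\label{l:count}
Let $G$ have weighted expansion $f$, and put $D=4f(4)+2$. Consider $N$ disjoint subtrees of $G$ in which all paths have weight at most $\Delta$. Then at most $DN$ pairs of them are joined by an edge with weight in $[\Delta,2\Delta)$.
\end{lemma}

\begin{proof}
Otherwise the graph of such pairs has a bipartite subgraph of minimum degree greater than $D/2$. In its larger side, take a minimal nonempty set $X$ that has at most $|X|$ neighbors. By minimality and Hall's theorem, $X$ is perfectly matched to its neighborhood. Merging the matched trees gives $|X|$ disjoint $(\Delta,4)$-clusters. More than $(D/2-1)|X|$ edges at $X$ are not in the matching, and at most two of them join any pair of clusters. We get a $(\Delta,4)$-minor with more than $f(4)|X|$ edges, a contradiction.
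\end{proof}

\begin{lemma}\label{l:light}
Let $G$ have weighted expansion $f\ge1$ and satisfy \eqref{eq:greedy}, where $\eps\le1$. Then $w(G)$ is $O(f(4)^2/\eps^4)$ times the weight of a minimum spanning tree.
\end{lemma}

\begin{proof}
We prove the following claim by induction on $|A|$, with $\Lambda=O(f(4)^2/\eps^4)$:
\begin{quote}
If $A\subseteq E(G)$, and $Y$ is a tree in $G-A$ that contains all ends of edges of $A$, then $w(A)\le\Lambda w(Y)$.
\end{quote}
The lemma is the case where $Y$ is a minimum spanning tree and $A$ is its complement. Assume $A\neq\emptyset$. Let $\alpha=\eps/10$, let $D$ be as in Lemma \ref{l:count}, and let $b$ be the least integer with $2^{b/2}\ge704D/\alpha$.

\step{The dominant scale.}
Let $n_j$ be the number of edges of $A$ with weight in $[2^j,2^{j+1})$, and choose $j$ to maximize $n_j2^{j/2}$. Let $A_0$ be this set of edges, $n=n_j$, and $\Delta=2^j$. Let $A'$ consist of the edges of $A$ of weight at least $2^b\Delta$. Summing $n_{j+i}\le n2^{-i/2}$ gives
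\begin{equation}\label{eq:dominant}
|A'|\le4n2^{-b/2},\qquad w(A\setminus A')\le5\cdot2^{b/2}n\Delta .
\end{equation}
Among the trees in $G-A'$ that contain all ends of edges of $A'$, let $Z$ minimize $w(Z)+\alpha w(Z\setminus Y)$. If $A'$ is empty, so is $Z$. Put $g=w(Y)-w(Z)$. Comparing $Z$ with $Y$ gives $w(Z\setminus Y)\le g/\alpha$, and hence $w(Y\setminus Z)\le2g/\alpha$. We will show that
\begin{equation}\label{eq:gain}
n\Delta=O(D/\alpha^3)\,g .
\end{equation}
By \eqref{eq:dominant}, we then have $w(A\setminus A')\le\Lambda g$ for a suitable $\Lambda$. Since $w(A')\le\Lambda w(Z)$ by induction, the claim follows.

\step{The tree $Z$ has no shortcuts.}
A vertex of $Z$ is \emph{special} if it is an end of an edge of $A'$, or has degree at least three in $Z$. Every leaf is special, so the special vertices cut $Z$ into at most $4|A'|$ paths, which we call \emph{segments}. A vertex of $Z$ is \emph{deep} if its distance in $Z$ to every special vertex exceeds $5\Delta$.

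Suppose that a deep vertex $p$ is joined to some $q\in Z$ by a walk in $G$ of weight $\lambda\le4.5\Delta$. This walk avoids $A'$. Follow $Z$ from $p$ towards $q$, until reaching $q$ or a special vertex. The walk can replace this subpath of $Z$, so by minimality the subpath has weight at most $(1+\alpha)\lambda<5\Delta$. Therefore
\begin{equation}\label{eq:exchange}
\text{$q$ lies on the segment of $p$, at distance at most $(1+\alpha)\lambda$ from $p$ along it.}
\end{equation}

\step{Centers.}
Among the ends of edges of $A_0$, choose a maximal set of \emph{centers} with pairwise distances greater than $\alpha\Delta$. A shortest-path forest grown from the centers to radius $\alpha\Delta$ consists of disjoint trees that contain all these ends. By \eqref{eq:greedy}, every edge of $A_0$ joins two different trees, and no two of them join the same pair. We regard $A_0$ as a graph on the centers.

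A center $x$ is \emph{near} if some vertex $x'$ of $Z$ is within distance $\alpha\Delta/4$ of it, and \emph{far} otherwise. Fix such an $x'$ for every near center. These vertices are more than $\alpha\Delta/2$ apart. A near center is \emph{deep} if $x'$ is deep, and \emph{shallow} otherwise. Each end of a segment accounts for at most $11/\alpha$ shallow centers. Hence their number satisfies
\[ n_{\rm sh}\le88|A'|/\alpha\le n/(2D). \]
Next, view the edges as intervals, and consider the disjoint balls of radius $\alpha\Delta/4$ around the far centers. They avoid $Z$. The tree $Y$ contains every center $x$, and it also contains the other end of an edge of $A_0$ at $x$, which is at distance at least $\Delta$. So $Y\setminus Z$ has weight at least $\alpha\Delta/4$ inside each ball. The number of far centers is therefore $n_{\rm far}\le8g/(\alpha^2\Delta)$.

\step{Counting $A_0$.} There are three kinds of edges.
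\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item By Lemma \ref{l:count}, at most $D(n_{\rm far}+n_{\rm sh})$ edges have no deep center.
\item Suppose $e$ joins a deep center $x$ to a near center $y$. Then $x'$ and $y'$ are joined by a walk of weight at most $w(e)+2.5\alpha\Delta$. If $e\notin Z$, then \eqref{eq:exchange} gives a walk between the ends of $e$ that avoids $e$ and has weight at most
\[ (1+\alpha)\bigl(w(e)+2.5\alpha\Delta\bigr)+2.5\alpha\Delta\le(1+\eps)w(e). \]
This contradicts \eqref{eq:greedy}. So $e\in Z\setminus Y$, and there are at most $g/(\alpha\Delta)$ such edges.
\item Fix a far center $y$. For its deep neighbors $x$, the vertices $x'$ are within distance $2.25\Delta$ of $y$. By \eqref{eq:exchange}, they all lie on a subpath of $Z$ of weight at most $10\Delta$. So $y$ has at most $21/\alpha$ deep neighbors.
\end{enumerate}
Altogether $n\le n/2+(D+21/\alpha)n_{\rm far}+g/(\alpha\Delta)$, which implies \eqref{eq:gain}.
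\end{proof}

\section{Approximation algorithms}\label{s:alg}

Throughout this section, $G$ has weighted expansion $f(r)=\kappa r^k$.

\subsection{Instances and pieces}

\subsubsection{Definitions}

An \emph{instance} is a connected multigraph $H$ with a \emph{table} $c_e:\{0,1,2\}\to\mathbb Q$ for each edge $e$. A \emph{solution} gives each edge a multiplicity $x_e\in\{0,1,2\}$, so that all degrees are even and the edges with $x_e>0$ connect $V(H)$. Its \emph{cost} is $\sum_ec_e(x_e)$, and its \emph{error} is its cost minus the optimum. An optimal tour uses no edge more than twice, so TSP is the case $H=G$ and $c_e(i)=i\,w(e)$.

Our instances are always topological minors of $G$. That is, $V(H)\subseteq V(G)$, and each edge $e$ of $H$ stands for a path $P_e$ of $G$ between its two distinct ends. These paths share no edges, and their interiors are disjoint from each other and from $V(H)$. Let $\ell(e)=w(P_e)$ be the \emph{length} of $e$, and let $\beta(e)$ be the largest weight of an edge of $P_e$. Such an instance is \emph{valid} if every edge satisfies
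\begin{equation}\label{eq:valid}
c_e(0)\le c_e(2)\le c_e(0)+2\beta(e),\qquad c_e(1)\le c_e(0)+\ell(e),\qquad c_e(2)\le c_e(1)+\ell(e).
\end{equation}
The initial instance is valid. By \eqref{eq:valid}, the entries of a table differ by at most $2\ell(e)$. Also, \emph{toggling} an edge, which means $0\to1$, $1\to2$ or $2\to1$, costs at most $\ell(e)$.

We say that $H$ \emph{reduces to $H'$ with loss $\mu$} if any solution of $H'$ can be turned, in polynomial time, into a solution of $H$ whose error is larger by at most $\mu$. Two simple reductions preserve validity:
\begin{itemize}[itemsep=0pt]
\item \emph{Freeing} $e$ sets its table to zero. The loss is at most $2\ell(e)$.
\item \emph{Softening} $e$ raises $c_e(0)$ to $c_e(2)$. The loss is at most $2\beta(e)$.
\end{itemize}

For a set $F$ of free edges, $H/F$ is obtained by contracting every component of $(V(H),F)$ and discarding $F$. All other edges are kept, possibly as loops.

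\begin{defn}
A \emph{piece} of $H/F$ is a connected subgraph $Q$, with at least one edge and with one or two distinguished vertices, its \emph{ports}. The other vertices of $Q$ are \emph{inner}, and all their incident edges must lie in $Q$.

Consider assignments of multiplicities to $E(Q)$ in which all inner vertices have even degree. If $Q$ has two ports, define $c_Q(i)$ to be the least cost of such an assignment in which
\begin{itemize}[itemsep=0pt]
\item for $i=0$: the ports have even degree, and every vertex is connected to a port;
\item for $i=1$: the ports have odd degree, and $V(Q)$ is connected;
\item for $i=2$: the ports have even degree, and $V(Q)$ is connected.
\end{itemize}
If $Q$ has one port, only $i=2$ is used. To \emph{solve} $Q$ is to find the minimizers. Let $\lambda(Q)$ be the length of a shortest path in $Q$ between the ports, or $0$ if there is one port. The \emph{gain} of $Q$ is $\ell(Q)-\lambda(Q)$.
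\end{defn}

\subsubsection{Replacing and solving pieces}

\begin{lemma}\label{l:replace}
Let $H$ be valid, let $F$ be a set of free edges, and suppose we are given edge-disjoint solved pieces of $H/F$. Then $H$ reduces with no loss to a valid instance $H'$, in which each two-port piece is replaced by one edge and each one-port piece is deleted. Moreover, $\ell(H)-\ell(H')$ is at least the total gain of the pieces.
\end{lemma}

\begin{proof}
First, $H$ and $H/F$ are equivalent. A solution of $H$ restricts to a solution of $H/F$ of the same cost. Conversely, a solution of $H/F$ leaves an even number of odd vertices in each component of $(V(H),F)$. Some subset of $F$ has exactly these as its odd vertices. Give its edges multiplicity $1$, and give the rest of $F$ multiplicity $2$.

Next, restrict a solution of $H/F$ to a two-port piece $Q$. The ports have equal parity, and every vertex is connected to a port. Seen from the rest of the graph, this assignment acts like one edge. Its multiplicity is $1$ if the ports are odd, $2$ if they are even and connected to each other, and $0$ otherwise. Conversely, the minimizer for $c_Q(i)$ can stand in for an edge of multiplicity $i$. So replacing $Q$ by an edge with table $c_Q$ is lossless. In the same way, deleting a one-port piece only shifts the optimum by a constant.

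To obtain $H'$, delete from $H$ the edges of the pieces and the components of $(V(H),F)$ that form inner vertices. For a two-port piece $Q$, let $P$ be a shortest path in $Q$ between the ports. Extend $P$ to a path of $H$ using free edges inside its inner vertices, and let the new edge stand for this path. Then $H'$ is a topological minor of $G$. Every free edge used in this way was already counted in $\ell(H)$, so the bound on $\ell(H')$ holds.

It remains to check \eqref{eq:valid} for $c_Q$. Clearly $c_Q(0)\le c_Q(2)$. Toggling all edges of $P$ shows that $c_Q(1)\le c_Q(0)+\ell(P)$ and $c_Q(2)\le c_Q(1)+\ell(P)$. Finally, if the minimizer for $c_Q(0)$ is disconnected, then it has two components, and some edge $e$ of $P$ joins them. Raising $x_e$ from $0$ to $2$ costs at most $2\beta(e)$.
\end{proof}

We use one external algorithm. Given a multigraph with rational edge costs of either sign, and a prescribed degree parity at each vertex, a cheapest edge set with these parities can be found in polynomial time, if one exists. This is the $T$-join problem; see \cite[Chapter 29]{Sch03}.

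\begin{lemma}\label{l:solve}
(A) A piece with at most $s$ inner vertices can be solved in time $3^{(s+2)^2}$ times a polynomial.

(B) Suppose that the inner vertices of a piece induce a nonempty connected graph whose non-loop edges all satisfy $c_e(0)=c_e(2)$, and that no edge joins two ports. Then the piece can be solved in polynomial time.
\end{lemma}

\begin{proof}
In both cases, every loop takes its cheapest multiplicity.

(A) For a bundle of parallel edges, all that matters is whether the total multiplicity is zero, odd, or positive and even. One scan finds the cheapest way to get each outcome. Then try all combinations of outcomes.

(B) We may restrict the edges between inner vertices to multiplicities $1$ and $2$, so the inner vertices are connected to each other. The remaining connectivity requirement is that an edge be used at each port, or at some port when computing $c_Q(0)$. Try all choices of these one or two edges, and restrict them to $\{1,2\}$ as well. Now every edge has one cost for being odd and one for being even, and only parity constraints are left. This is a $T$-join problem.
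\end{proof}

\subsection{Cutting a graph into parts with two ports}

Let $J$ be a multigraph, let $B\subseteq V(J)$, and let $F$ be a set of edges with both ends in $B$. The components of $(B,F)$ are \emph{hubs}. A \emph{bridge} is either an edge outside $F$ with both ends in $B$, or a component of $J-B$ together with all its incident edges and their ends in $B$. The bridges partition $E(J)\setminus F$. The next lemma makes no assumption on the structure of $J$.

\begin{lemma}\label{l:ports}
For every $\eps\in(0,1)$ there is a number $C=2^{O(1/\eps^2)}$, with $C\ge1$, for which the following holds. Let $J$ have edge lengths in $(0,1]$ with total length at most $S$, and let $T\subseteq V(J)$ meet every component. One can compute, in polynomial time, sets $B\supseteq T$ and $F$ such that
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\ell(F)\le\eps S+C|T|$,
\item every bridge touches at most two hubs, and
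\item distinct hubs are at distance more than $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $J$ is connected. We build a tree of few shortest paths that passes near every vertex, and then cut $J$ around the places where the tree ends or branches.

\step{The tree.}
Let $P_1$ be a single vertex of $T$. For $j\ge2$, let $P_j$ be a shortest path from a vertex $v_j$ to $Y_{j-1}=P_1\cup\dots\cup P_{j-1}$, and let $u_j$ be its end in $Y_{j-1}$. First let $v_j$ run through the rest of $T$. After that, let $v_j$ be a vertex farthest from $Y_{j-1}$, until all vertices are reached. The path lengths $t_j$ in this second phase are nonincreasing, and their sum is at most $S$. For $h=\lceil1000/\eps^2\rceil$ we get
\[ \sum_{i=0}^{h-1}2^i\cdot\bigl|\{j: t_j>2^i\}\bigr|\le2S . \]
Choose $R=2^i$ for which the summand is at most $2S/h$, and discard the paths of the second phase with $t_j\le R$. The remaining paths $P_1,\dots,P_q$ form a tree $Y$, where $q\le|T|+2S/(hR)$. Every vertex $v$ is within distance $R$ of a nearest vertex $\pi(v)\in Y$. By construction,
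\begin{equation}\label{eq:foot}
\dist(x,Y_{j-1})=\dist(x,u_j)\qquad\text{for all $j\ge2$ and $x\in P_j$.}
\end{equation}

\step{Marks.}
Let $L=10R/\eps$. On every path, mark its two ends. In addition, for each $j\ge2$, take the earliest path that has a vertex within distance $2L$ of $u_j$, and mark one such vertex $z_j$ on that path. There are at most $3q$ marks. A vertex $x$ of $P_i$ is \emph{calm} if it is at distance more than $4L$ from all marks of $P_i$. We claim that
\begin{equation}\label{eq:calm}
\text{no path other than $P_i$ has a vertex within distance $L$ of a calm vertex $x\in P_i$.}
\end{equation}
Suppose that $y\in P_j$ is such a vertex. If $j<i$, then \eqref{eq:foot} gives $\dist(x,u_i)\le L$, a contradiction. If $j>i$, then \eqref{eq:foot} gives $\dist(y,u_j)\le L$, so $\dist(x,u_j)\le2L$. Hence $z_j$ was marked on $P_i$ or on an earlier path, and $\dist(x,z_j)\le4L$. The first option contradicts calmness. So does the second, since it gives $\dist(x,u_i)\le4L$ by \eqref{eq:foot}.

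Let $g(v)$ be the distance from $v$ to the set of vertices of $Y$ that are not calm. The \emph{sleeve} of a mark on $P_i$ is the subpath formed by the vertices of $P_i$ within distance $5L$ of the mark. By \eqref{eq:calm}, every vertex $x\in Y$ with $g(x)\le L$ lies on a sleeve.

\step{The cut.}
Given $\theta\in[R,L-R]$, an edge $uv$ is \emph{crossing} if $g(u)\le\theta<g(v)$. Let $F$ consist of the sleeves, the crossing edges $uv$, and for each crossing edge a shortest path from $u$ to $\pi(u)$. Note that $\pi(u)$ is on a sleeve. Let $B$ be the set of vertices of all these paths. Then $T\subseteq B$, and there are at most $3q$ hubs. Every vertex of $B$ is within distance $R+1$ of a sleeve in its own hub.

For a uniformly random $\theta$, an edge $e$ is crossing with probability at most $\ell(e)/(L-2R)\le\eps\ell(e)/(8R)$, and in that case it contributes at most $2R$ to $\ell(F)$. Only polynomially many values of $\theta$ need to be tried. So we can find one for which these contributions total at most $\eps S/4$.

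No bridge contains a crossing edge. Hence every bridge is either \emph{low}, with $g\le\theta$ on all its vertices, or \emph{high}, with $g>\theta$ on all its vertices. If $v$ is in a low bridge, then $\pi(v)$ is on a sleeve, so $v$ is within distance $R$ of $B$.

We claim that a high bridge touches at most two hubs. For its vertices $v$ we have $g(\pi(v))>0$, so $\pi(v)$ is calm. Adjacent vertices have projections at distance at most $2R+1\le L$. By \eqref{eq:calm}, all projections therefore lie on one path $P_i$, between the same two consecutive marks $z$ and $z'$. Now let $v\in B$ be a vertex of the bridge. Its hub contains a sleeve with a vertex $y$ at distance at most $2R+1$ from $\pi(v)$. By \eqref{eq:calm}, this sleeve is part of $P_i$, and $y$ lies between $z$ and $z'$. The sleeve contains a mark of $P_i$, so it contains $z$ or $z'$. Thus $v$ is in the hub of $z$ or of $z'$.

\step{Merging.}
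While two hubs are within distance $2R+1$, take a closest pair, and add a shortest path between them to $F$ and $B$. This path lies inside one bridge. If that bridge is high, then its two hubs merge, and all its remaining parts touch only the merged hub. So high bridges continue to touch at most two hubs.

At the end, distinct hubs are more than $2R+1\ge3$ apart. Every vertex of a low bridge is within distance $R$ of some hub. This hub is unique, and it is the same for adjacent vertices. So a low bridge touches only one hub. Finally,
\[
\ell(F)\le3q\cdot10L+\frac{\eps S}4+3q\cdot3R\le\frac{309\,qR}{\eps}+\frac{\eps S}4\le\frac{309\cdot2^h}{\eps}|T|+\eps S .\qedhere
\]
\end{proof}

\subsection{One round}

\begin{lemma}\label{l:round}
Let $0<\eps\le1/12$, and let $H$ be a valid instance with at least one edge. Then $H$ reduces to a valid instance $H'$ with fewer edges and with $\ell(H')\le\ell(H)$, with loss at most $32\eps(\ell(H)-\ell(H'))$. The running time is a polynomial times a function of $\eps$, $\kappa$ and $k$.
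\end{lemma}

\begin{proof}
\emph{The region.}
Let $X\subseteq V(H)$ be a smallest nonempty set with at most two leaving edges, where $X=V(H)$ is allowed. The graph $H[X]$ is connected, and $X$ can be found by trying all ways to delete at most two edges. If $X$ is a single vertex, then its one or two edges form a piece, and Lemma \ref{l:replace} finishes the proof. So assume that $|X|\ge2$. By the choice of $X$,
\begin{equation}\label{eq:three}
\text{at least three edges of $H$ leave every nonempty proper subset of $X$.}
\end{equation}
Let $T_0$ be the set of ends in $X$ of the edges that leave $X$. If there are none, let $T_0$ consist of any one vertex of $X$.

\step{The dominant scale.}
Let $C$ be as in Lemma \ref{l:ports}, and put $\eta=\eps/(18C)$. Let $K=2^b$, where $b$ is the least integer with $(1+\eta)^{-b}\le\eta$. Let $S_i$ be the total length of the edges of $H[X]$ of length at most $2^i$. Choose the integer $i$ that maximizes $S_i/(1+\eta)^i$. After rescaling, we may assume that $i=0$. Writing $S=S_0>0$, we have $S_j\le(1+\eta)^jS$ for all integers $j$.

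An edge of $H[X]$ is \emph{short} if its length is at most $1/K$, and \emph{long} if its length exceeds $1$. The short edges have total length $S_{-b}\le\eta S$. The number of long edges is at most
\[
\sum_{j\ge1}\frac{S_j-S_{j-1}}{2^{j-1}}=\sum_{j\ge1}\frac{S_j-S}{2^j}\le S\sum_{j\ge1}\frac{(1+\eta)^j-1}{2^j}=\frac{2\eta S}{1-\eta}\le4\eta S .
\]
Free the set $F_0$ of short edges, with loss at most $2\eta S$. Let $J$ be obtained from $H[X]/F_0$ by deleting the long edges. We call its vertices \emph{nodes}. It has at most $KS$ edges, and $(1-\eta)S\le\ell(J)\le S$.

In each of the two cases below, we find solved pieces of total gain at least $S/4$, at a total loss of at most $8\eps S$. Every two-port piece will have at least two edges. Lemma \ref{l:replace} then completes the proof.

\step{Case 1: $S<1/(4\eta)$.}
There are no long edges. So $J$ is a piece of $H/F_0$, and its ports are the nodes that meet $T_0$. It has at most $K/(4\eta)$ edges, and Lemma \ref{l:solve}(A) solves it. If it has two ports, then each vertex of $T_0$ has exactly one edge leaving $X$. By \eqref{eq:three}, every cut of $H[X]$ that separates these two vertices has at least two edges. By Menger's theorem, $J$ has two edge-disjoint paths between the ports. So, with one port or two, the gain is at least $\ell(J)/2\ge S/4$.

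\step{Case 2: $S\ge1/(4\eta)$.}
Let $T_1$ consist of the nodes that meet $T_0$, or contain an end of a long edge, or contain short edges of total length more than $1$. Then $|T_1|\le2+8\eta S+\eta S\le17\eta S$. Since $H[X]$ is connected, $T_1$ meets every component of $J$. Hence $\Gamma=J-T_1$ has at most $2KS$ nodes.

Call a non-loop edge $e$ of $J$ \emph{rigid} if $\beta(e)>\eps\ell(e)$. Soften all other non-loop edges of $J$, with loss at most $2\eps S$. For a rigid edge $e$, the path $P_e$ contains an edge of weight at least $\Delta=\eps/K$.

We check the hypothesis of Lemma \ref{l:sep} for $\Gamma$. Consider $t$ disjoint, pairwise adjacent subtrees of $\Gamma$, each with a rigid edge and with no path of more than $2h+1$ edges. Expand each node into a spanning tree of its short edges, and then expand every edge $e$ into $P_e$. This gives disjoint subtrees of $G$ in which all paths have weight at most $4h+3$. For each pair of trees, choose an edge $e$ of $\Gamma$ between them, and attach all of $P_e$ except its last edge to the tree where $P_e$ starts. The trees remain disjoint, and their paths have weight at most $4h+5\le9h$. They are now pairwise joined by edges of $G$ of weight at most $1$. So they form a complete $(\Delta,9hK/\eps)$-minor, and
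\[ t\le2f(9hK/\eps)+1\le ah^k,\qquad\text{where } a=3\kappa(9K/\eps)^k . \]

Apply Lemma \ref{l:sep} with $\delta=\eta/(2K)$. We get a set $Z$ of at most $\eta S$ nodes such that every component of $\Gamma-Z$ has no rigid edge or at most $s=O((a^2/\delta)^{4k+4})$ nodes. Apply Lemma \ref{l:ports} to $J$ and $T=T_1\cup Z$. Since $|T|\le18\eta S$, we get $\ell(F)\le2\eps S$. Free $F$. The total loss is at most $2\eta S+2\eps S+4\eps S\le8\eps S$.

A node outside $T$ is incident neither to a long edge nor to an edge that leaves $X$. So every bridge becomes a piece of $H/(F_0\cup F)$, whose ports are the one or two hubs it touches. Its inner nodes, if it has any, form a connected subgraph of $\Gamma-Z$. Therefore Lemma \ref{l:solve} solves it, by part (A) or by part (B).

It remains to bound the gain. A one-port piece $Q$ has gain $\ell(Q)$. Let $Q$ have two ports, so that $\ell(Q)\ge\lambda(Q)>3$. At most one edge of $Q$ separates the ports. Indeed, if two edges did, then the inner nodes between them would form a nonempty proper subset of $X$ with only two leaving edges, contradicting \eqref{eq:three}. After doubling the separating edge, if there is one, Menger's theorem gives two edge-disjoint paths between the ports. Hence
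\[ 2\lambda(Q)\le\ell(Q)+1\le\tfrac43\ell(Q), \]
and $Q$ has gain at least $\ell(Q)/3$. The total gain is thus at least $(\ell(J)-\ell(F))/3\ge(1-3\eps)S/3\ge S/4$.
\end{proof}

\subsection{The result}

\begin{theorem}\label{t:main}
Fix $k\ge1$. Given a connected graph $G$ with weighted expansion $\kappa r^k$, and $\eps\in(0,1)$, one can compute a tour of weight at most $(1+\eps)\opt(G)$ deterministically, in time
\[ \exp\Bigl(\exp\bigl(\exp((2\kappa/\eps)^{O(1)})\bigr)\Bigr)\cdot N^{O(1)} . \]
Here $N$ is the size of the input, and the exponent of $N$ is an absolute constant.
\end{theorem}

\begin{proof}
Replace $G$ by its greedy spanner $G'$. Then $\opt(G')\le(1+\eps)\opt(G)$, and $G'$ has the same bound on its weighted expansion. A tour is at least as heavy as a minimum spanning tree. So Lemma \ref{l:light} gives $w(G')\le\Lambda\opt(G')$ for some $\Lambda=O(f(4)^2/\eps^4)$ with $\Lambda\ge1$.

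Starting from the TSP instance on $G'$, apply Lemma \ref{l:round} with $\eps'=\eps/(32\Lambda)$ until a single vertex remains. This takes at most $|E(G')|$ rounds, and the empty solution of the last instance has no error. The losses telescope. Undoing the reductions therefore gives a tour with error at most $32\eps'w(G')\le\eps\opt(G')$. Its weight is at most $(1+\eps)^2\opt(G)$, and we rescale $\eps$.

Every table entry is a combination of input weights with coefficients in $\{0,1,2\}$, so the numbers stay short. In Lemma \ref{l:round} we have $1/\eta=2^{O(1/\eps'^2)}$ and $\log K=O(\eta^{-1}\log\eta^{-1})$. The pieces solved by brute force have $(\kappa K)^{O(1)}$ vertices. This gives the stated running time.
\end{proof}

\begin{remark}
The theorem extends to walks with prescribed distinct ends $u$ and $v$. Let $M$ be the weight of a minimum spanning tree. The best such walk has weight between $M$ and $2M$. Add a new $u$--$v$ path with three edges, each of weight $3M$. This increases $f$ by at most $2$. The new optimum is at most $11M$, and any tour lighter than $12M$ traverses the new path exactly once. Removing that path from a $(1+\eps)$-approximate tour, for $\eps<1/11$, leaves a $(1+11\eps)$-approximate walk.
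\end{remark}

\subsection{Geometric applications}

Combining Lemma \ref{l:network}, Observation \ref{o:basic}(B) and Theorem \ref{t:main} gives the following.

\begin{theorem}\label{t:networks}
Fix $d$, $\rho$ and $c$. TSP has a deterministic EPTAS on $\rho$-dense networks in $\R^d$ in which every weight $w(e)$ is within a factor of $c$ of $\varphi(|e|)$, for some cost function $\varphi$. This covers the drawings and the intersection graphs of Example \ref{e:networks}, with weights $|e|^\gamma$ for any $0\le\gamma\le1$.
\end{theorem}

The algorithm needs neither the drawing nor the function $\varphi$. For fat objects with Euclidean weights, we can also drop the assumption of low density. To do so we first sparsify the graph using nets, in the spirit of \cite{FK12}.

\begin{theorem}\label{t:fat}
Fix $d$ and $c\ge1$. Let $V$ be a finite set in a metric of doubling dimension $d$, with given radii $r_p\in(0,\infty]$ for $p\in V$. Let $G$ be a connected graph on $V$, weighted by the distances $|pq|$. Suppose that $pq$ is an edge whenever $|pq|\le\min(r_p,r_q)$, and that every edge satisfies $|pq|\le c\max(r_p,r_q)$. Then TSP on $G$ has a deterministic EPTAS.
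\end{theorem}

For example, the theorem applies to the intersection graph of any objects in $\R^{O(1)}$ that each contain a ball of radius $r_p$ around a center $p$, and lie in the concentric ball of radius $cr_p/2$. With infinite radii, it applies to the doubling metric itself.

\begin{proof}
Let $\eps\le1/2$. For each integer $i$, let $N_i$ be a maximal subset of $\{q:r_q\ge2^i/c\}$ with pairwise distances greater than $\eps2^i/c$. We build a graph $G'$ on $V$. Consider an edge $pq$ of $G$ with $|pq|\in[2^i,2^{i+1})$ and $r_q\ge r_p$. Then $r_q\ge2^i/c$, so some $q'\in N_i$ is within distance $\eps2^i/c$ of $q$. Either $q'=q$, or $qq'$ is an edge of $G$. Add to $G'$ the edge $pq'$, with weight $|pq|+|qq'|\in[2^i,2^{i+2})$.

Every edge of $G'$ stands for a walk of the same weight in $G$. Conversely, induction on $|pq|$ shows that every edge $pq$ of $G$ satisfies
\[ \dist_{G'}(p,q)\le|pq|+|qq'|+(1+4\eps)|qq'|\le(1+4\eps)|pq| . \]
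So it suffices to approximate TSP in $G'$.

A $(\Delta,r)$-cluster of $G'$ has an edge with weight in $[\Delta,r\Delta]$. Hence it contains a point of some $N_i$ with $\Delta/4<2^i\le r\Delta$. For adjacent clusters, these points are within distance $3r\Delta$. There are $O(\log2r)$ relevant values of $i$, and each $N_i$ has $(cr/\eps)^{O(d)}$ points in a ball of that radius. So every $(\Delta,r)$-minor of $G'$ has maximum degree $(cr/\eps)^{O(d)}$, and Theorem \ref{t:main} applies.
\end{proof}

\section{Hardness of approximation}\label{s:hard}

We show that the range of exponents in Theorem \ref{t:networks} cannot be enlarged. De Berg et al.\ \cite{BNSWW10} proved a related result for point sets in $\R^3$ and exponents greater than $1$.

\begin{theorem}\label{t:hard}
Fix $\gamma\notin[0,1]$. Unless $\mathrm P=\mathrm{NP}$, there is no PTAS for TSP on straight-line drawings in the plane with segments of density $O(1)$ and weights $|e|^\gamma$.
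\end{theorem}

\begin{proof}
Let $G_0$ be a connected unweighted cubic graph with $n$ vertices. Let $M$ be a large integer. Put $\lambda=1/M$ if $\gamma>1$, and $\lambda=M$ if $\gamma<0$. Let $u=\max(1,\lambda)$.

Draw the $j$th edge of $G_0$ as the unit segment from $(3ju,0)$ to $(3ju+1,0)$, and assign the ends of the segment to the two ends of the edge. Draw the $i$th vertex as a \emph{comb}: three vertical segments run from its assigned points up to the line $y=iu$, where a horizontal segment joins them. Subdivide the combs into edges with lengths in $[\lambda/4,\lambda]$, avoiding the points where different combs cross. Call the resulting drawing $G$.

A set of diameter at most $1$ meets at most one of the unit segments. A set of diameter at most $\lambda$ meets $O(1)$ of the lines that support the combs, and $O(1)$ edges on each such line. So the density is $O(1)$.

The combs have $O(n^2u/\lambda)$ edges. Their total weight is $O(n^2M^{1-\gamma})$ if $\gamma>1$, and $O(n^2M^\gamma)$ if $\gamma<0$. For a suitable $M=n^{O(1)}$, it is at most $1/2$. Contracting the combs turns a tour of $G$ into a tour of $G_0$ that is no heavier. Conversely, an optimal tour of $G_0$ extends to a tour of $G$ that uses each comb edge once or twice. Hence $\opt(G_0)\le\opt(G)\le\opt(G_0)+1$. Since $\opt(G_0)\ge n$, a PTAS for these drawings would give one for unweighted cubic graphs, contradicting \cite{KS15}.
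\end{proof}

\begin{remark}
By Lemma \ref{l:network} with $\varphi\equiv1$, these drawings have weighted polynomial expansion under unit weights. So the hypothesis of Theorem \ref{t:main} has to involve the actual weights.

It is also essential that the tour visits every vertex. Subdivide each edge of a cubic $n$-vertex graph $n$ times. A set of radius $r$ then contains at most $2r+1$ original vertices, so the expansion is linear. But finding a shortest walk through the original vertices is the original problem, which is APX-hard.
\end{remark}

\section{Conclusions}\label{s:concl}

We gave a single condition on weighted graphs that suffices for an EPTAS for TSP. It covers low-density networks with their natural lengths, and it also covers excluded minors and, after sparsification, low dimension. For low-density networks whose costs are powers of the length, we determined exactly when a PTAS exists.

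Several questions remain. Can the dependence on $\eps$ be lowered to $2^{\mathrm{poly}(1/\eps)}$? Can the algorithm be made to run in near-linear time? Finally, Definition \ref{d:exp} asks each cluster to contain a heavy edge. Does the theorem still hold if one only bounds the density of those minors in which the edges \emph{between} the clusters are heavy?

\end{document}
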